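\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\Ga{\mathbb{G}_a}
\def\Gm{\mathbb{G}_m}
\def\Q{\overline{\mathbb{Q}}_\ell}
\def\Gb{\overline{G}}
\def\bG{{\bf G}}
\def\bU{{\bf U}}
\def\bB{{\bf B}}
\def\bH{{\bf H}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\cY{\mathcal{Y}}

\begin{document}

\title{Note on the Bessel functions of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

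\begin{abstract}
Every generic irreducible character of a finite reductive group $G(\F_q)$ has a Bessel function, in the sense of Gelfand and Graev. For ${\rm GL}_2$ its values are Kloosterman sums. We prove the analogue of Weil's bound for all values of all Bessel functions: on the Bruhat cell attached to a parabolic subgroup $P$ they are at most $|W/W_P|\,q^{-\dim(G/P)/2}$ in absolute value, and the constant is optimal. No restriction is placed on $G$, on $q$ or on the character.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $k=\overline{\F}_q$, and let $F$ be the Frobenius of an $\F_q$-structure on $G$. Choose opposite $F$-stable Borel subgroups $B=TU$ and $B^-=TU^-$, and let $W$ be the Weyl group of $T$, with longest element $w_0$. Let $\psi$ be a non-trivial additive character of $\F_q$. Let $\phi:U\to\Ga$ be a homomorphism over $\F_q$ which is \emph{generic}, that is, a linear combination of the simple root coordinates with no zero coefficient.

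An irreducible character $\pi$ of $G^F$ is \emph{generic} if it occurs in the Gelfand-Graev character ${\rm Ind}_{U^F}^{G^F}(\psi\circ\phi)$. Its \emph{Bessel function} \cite{GG} is
\begin{equation}\label{defJ}
J_\pi(g)=\frac{1}{|U^F|}\sum_{u\in U^F}\psi(-\phi(u))\,\pi(ug),\qquad g\in G^F.
\end{equation}
This is the matrix coefficient of a unit Whittaker vector, so $|J_\pi(g)|\leq 1$. The problem we solve is to find its true size.

\bigskip
{\bf The Riemann hypothesis for Bessel functions}
\bigskip

\noindent Call $g\in G$ \emph{relevant} if $\phi(u)=\phi(g^{-1}ug)$ for all $u\in U\cap gUg^{-1}$. The function $J_\pi$ vanishes at the other elements. A relevant element lies in a Bruhat cell $Bw_Iw_0B$, where $I$ is a set of simple roots and $w_I$ is the longest element of $W_I$. With $P_I$ the standard parabolic subgroup of type $I$, put
$$
d_I=\dim G/P_I,\qquad h_I=|W/W_I|.
$$
We write $\pi_n$ for the base change of $\pi$ to $G^{F^n}$ (see \S\ref{DLsec}).

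\begin{theorem}\label{main}
Let $\pi$ be a generic irreducible character of $G^F$ and let $g\in G^F\cap Bw_Iw_0B$ be relevant. There are algebraic numbers $a_1,\dots,a_{h_I}$, all of whose complex conjugates have absolute value $q^{d_I/2}$, such that
$$
J_{\pi_n}(g)=(-1)^{d_I}\,q^{-nd_I}\,(a_1^n+\cdots+a_{h_I}^n)\qquad\text{for all }n\geq 1.
$$
In particular
\begin{equation}\label{bound}
|J_\pi(g)|\leq h_I\,q^{-d_I/2}.
\end{equation}
\end{theorem}

By Dirichlet's approximation theorem, $\limsup_n q^{nd_I/2}|J_{\pi_n}(g)|=h_I$. Hence neither the exponent nor the constant in (\ref{bound}) can be improved. For ${\rm GL}_n$ and a block antidiagonal matrix $g$ with scalar blocks of sizes $n_1,\dots,n_s$, the bound reads
$$
|J_\pi(g)|\leq\frac{n!}{n_1!\cdots n_s!}\;q^{-\frac12\sum_{i<j}n_in_j}.
$$

\bigskip
{\bf Reduction to the torus}
\bigskip

\noindent We follow the method by which Laumon and Letellier \cite{LL} computed the Braverman-Kazhdan kernels. They work with gamma functions which depend only on the Lusztig series, and which can therefore be evaluated on Deligne-Lusztig characters. All the rational maximal tori are then handled by a single geometric construction on $T$, in which only the Weil structure varies.

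We apply this to the function $\pi\mapsto J_\pi(g)$, whose expression in terms of Deligne-Lusztig characters goes back to Curtis \cite{Cu}. Vanishing and dimension of cohomology do not depend on a Weil structure. Thus Theorem \ref{main}, for cuspidal characters as well as for all others, reduces to a statement about the exponential sums of the principal series.

\bigskip
{\bf The geometric statement}
\bigskip

\noindent For $g$ relevant, consider the variety and the function
$$
X_g=UgU\cap B^-,\qquad f(u_1gu_2)=\phi(u_1)+\phi(u_2),
$$
and let $\tau:B^-\to T$ be the projection. Write $\cL_\psi(f)$ for the pull-back by $f$ of the Artin-Schreier sheaf.

\begin{theorem}\label{geom}
Let $g\in Bw_Iw_0B$ be relevant, let $\cL$ be a Kummer sheaf on $T$, and put $\cF=\cL_\psi(f)\otimes\tau^*\cL$. The variety $X_g$ is smooth and affine of dimension $d_I$, and:

(1) the map $H^i_c(X_g,\cF)\to H^i(X_g,\cF)$ is an isomorphism for all $i$, and both groups vanish for $i\neq d_I$;

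(2) $\dim H_c^{d_I}(X_g,\cF)=h_I$.
\end{theorem}

The proof takes place on the wonderful compactification of $G$. The Whittaker sheaf on $UgU$ vanishes at the boundary in a strong sense, and a transversality argument shows that this survives restriction to $B^-$. This gives (1). For (2) we let $g$ tend to a boundary stratum, where the cohomology breaks up into $h_I$ pieces of Euler characteristic $(-1)^{d_I}$.

\bigskip

For ${\rm GL}_2$ the estimate (\ref{bound}) is Weil's bound. For ${\rm GL}_n$ and blocks of sizes $1,n-1$, the values are the Kloosterman sums of Deligne \cite{De1} and their twisted forms \cite{Ka,CS}. The closest earlier result is due to Zelingher \cite{Ze}. He treats ${\rm GL}_n$ with two blocks, by identifying the values with traces on exterior powers of exotic Kloosterman sheaves. For the principal series of a split group and $P_I$ cominuscule, the sums are traces of the Kloosterman sheaves of Heinloth, Ng\^o and Yun \cite{HNY}, through the comparison of Lam and Templier \cite{LT}. To our knowledge, the general case was open even for ${\rm GL}_n$.

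The pair $(X_g,f)$ is the geometric crystal of Berenstein and Kazhdan \cite{BeK}, and is Rietsch's mirror of a flag variety of the dual group \cite{Rie}. Over $\mathbb{C}$ the mirror conjecture for it was proved by Chow \cite{Ch}. Theorem \ref{geom} gives the $\ell$-adic counterpart of the resulting rank formula, in every characteristic, and does not use that work.

Two devices in the proof are borrowed. Proving cleanness by means of stabilizers is the method of Bezrukavnikov, Braverman and Mirkovi\'c \cite{BBM}. The degeneration of \S\ref{euler} is modelled on the asymptotics of $p$-adic matrix coefficients \cite{BzK} and on their geometric versions \cite{ENV,DG}.

\section{Reminders and notations}

Let $p$ be the characteristic of $k$. We fix a prime $\ell\neq p$ and an isomorphism $\Q\simeq\mathbb{C}$. All sheaf operations are derived.

\subsection{Reductive groups}

The simple roots are $\alpha_1,\dots,\alpha_r$, and we identify them with their indices. For a set $J$ of simple roots, $P_J=L_JN_J$ and $P_J^-=L_JN_J^-$ are the standard parabolic subgroup and its opposite. We put $U_J=U\cap L_J$, $U_J^-=U^-\cap L_J$ and $\nu=\dim U$. The variety of Borel subgroups is denoted by $Y$, and $y_+,y_-\in Y$ are the points $B$, $B^-$.

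\begin{lemma}\label{simple}
If $x\in G$ does not lie in $N_JP_J^-$, then $U\cap xN_J^-x^{-1}$ contains a $U$-conjugate of a simple root subgroup.
\end{lemma}

\begin{proof}
Write $x\in u\dot wP_J^-$ with $u\in U$ and $w\neq 1$ of minimal length in $wW_J$. Take $\alpha$ simple with $w^{-1}\alpha<0$. Since $w$ preserves the sign of the roots of $L_J$, the root $w^{-1}\alpha$ is a root of $N_J^-$. So $uU_\alpha u^{-1}$ has the required property.
\end{proof}

Relevance of $g$ depends only on $UgU$. The next lemma is classical.

\begin{lemma}\label{rel}
If $g\in N_G(T)$ is relevant, its image in $W$ is $w_Iw_0$ for some $I$. If it is not relevant, then $u\mapsto\phi(u)-\phi(g^{-1}ug)$ is a non-zero linear form on some root subgroup of $U\cap gUg^{-1}$.
\end{lemma}

\begin{proof}
The map in question is a homomorphism and is linear on each root subgroup, which gives the second assertion. Suppose $g$ is relevant, with image $vw_0$. Let $I$ be the set of simple $\alpha$ with $v^{-1}\alpha<0$. By relevance, $I'=-v^{-1}(I)$ consists of simple roots. Then $v^{-1}w_I$ sends $I$ to positive roots. For a simple root $\beta\notin I$, the root $v^{-1}w_I\beta$ is congruent modulo the span of $I'$ to $v^{-1}\beta$, which is positive and outside this span. So $v^{-1}w_I$ preserves the positive roots, and $v=w_I$.
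\end{proof}

\subsection{Sheaves}\label{sheaves}

Let a connected group $H$ act on a variety $Z$ through $a:H\times Z\to Z$, and let $\eta:H\to\Ga$ be a homomorphism. We call a complex $\cE$ on $Z$ \emph{$\eta$-equivariant} if $a^*\cE\simeq\cL_\psi(\eta)\boxtimes\cE$. A point $z$ is \emph{null} if it is fixed by a subgroup $\Ga\subset H$ on which $\eta$ is a non-zero linear form. Restricting to $\Ga\times\{z\}$ shows that
\begin{equation}\label{null}
\cE_z=0\quad\text{if $\cE$ is $\eta$-equivariant and $z$ is null.}
\end{equation}
For example, by Lemma \ref{simple} every point of $Y$ outside the open orbit $Uy_-$ is null for $(U,\phi)$.

We write $\chi_c$ for the Euler characteristic with compact support. If a torus $S$ acts on $Z$, then $\chi_c(Z)=\chi_c(Z^S)$.

\begin{lemma}\label{tame}
Let $f:Z\to\A^1$ be a function and let $\cL$ be a local system of rank one on $Z$, of finite order prime to $p$. Then $\chi_c(Z,\cL_\psi(f)\otimes\cL)=\chi_c(Z,\cL_\psi(f))$.
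\end{lemma}

\begin{proof}
Both cohomologies are isotypic parts of $H_c^*(Z')$, where $Z'\to Z$ is a torsor under $C\times\F_q$ and $C$ is cyclic of order prime to $p$. By \cite[Theorem 3.2]{DL}, an element $(c,b)$ with $c\neq1$ has alternating trace zero on $H_c^*(Z')$, because $c$ has no fixed point. So the Euler characteristic of an isotypic part does not depend on the character of $C$.
\end{proof}

We also use a theorem of Richarz \cite[Theorem 3.3]{Ri}. Let $\Gm$ act on a smooth projective variety $Z$, and trivially on $\A^1$. Hyperbolic localization is the functor which restricts a complex to the attracting locus and then takes the direct image with proper support to the fixed locus. The theorem says that, for $\Gm$-equivariant complexes on $Z\times\Gm$, this functor commutes with nearby cycles at $0\in\A^1$. It is stated for torsion coefficients, which suffices for Euler characteristics.

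\subsection{Deligne-Lusztig characters}\label{DLsec}

Let $S$ be an $F$-stable maximal torus of $G$ and $\theta$ a character of $S^F$. As usual, $\epsilon_G$ and $\epsilon_S$ are the signs $(-1)^{\F_q\text{-rank}}$. For the following theorem see \cite[\S10]{DL} when the center is connected, and \cite{DLM,Cu} in general.

\begin{theorem}\label{GGthm}
Exactly one generic irreducible character $\pi(S,\theta)$ occurs in $R_S^G(\theta)$, and its multiplicity is $\epsilon_G\epsilon_S$. Every generic irreducible character is of this form.
\end{theorem}

Given $\pi$, we choose $(S,\theta)$ with $\pi=\pi(S,\theta)$. Then $\pi_n$ denotes the character of $G^{F^n}$ attached to $(S,\theta\circ{\rm Nr}_{F^n/F})$, the additive character being $\psi\circ{\rm Tr}_{\F_{q^n}/\F_q}$. The sign $\epsilon_S$ is the determinant of minus the Galois generator acting on the character lattice of $S$, and $\epsilon_G=\epsilon_T$. Hence over $\F_{q^n}$ the sign in Theorem \ref{GGthm} is $(\epsilon_G\epsilon_S)^n$.

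Let $\cL_\theta$ be the Kummer sheaf on $S$ with trace function $\theta$. Take its direct image under the covering $G/S\times S_{\rm rs}\to G_{\rm rs}$ of the regular semisimple locus. Let $K_{S,\theta}$ be the intersection complex on $G$ extending this local system, with no shift. It is defined over $\F_q$.

\begin{theorem}[Lusztig \cite{Lu}, Shoji {\cite[Theorem 5.5]{Sh}}]\label{LS}
For every $q$, the trace function of $K_{S,\theta}$ on $G^F$ is $R_S^G(\theta)$.
\end{theorem}

Put $\widetilde G=\{(x,y)\in G\times Y\,|\,xy=y\}$ and $\tilde\tau(x,hy_-)=\tau(h^{-1}xh)$. The projection ${\rm pr}:\widetilde G\to G$ is small. Therefore, over a finite extension of $\F_q$ which splits $S$ and $T$, we have
\begin{equation}\label{springer}
K_{S,\theta}\simeq{\rm pr}_!\,\tilde\tau^*\cL
\end{equation}
for a Kummer sheaf $\cL$ on $T$.

\section{Preliminaries}\label{prelim}

In \S\ref{wonder} and \S\ref{limits} the group $G$ is adjoint. We identify $T$ with $\Gm^r\subset\A^r$ by means of the simple roots. The group $\bG=G\times G$ acts on $G$ by $(g_1,g_2)x=g_1xg_2^{-1}$. We fix a set $I$ of simple roots and denote by $\lambda$ the sum of the fundamental coweights outside $I$. It extends to a morphism $\lambda:\A^1\to\A^r$.

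\subsection{The wonderful compactification}\label{wonder}

The following facts hold in every characteristic \cite[\S6.1]{BrK}. The wonderful compactification $\Gb$ is a smooth projective $\bG$-variety, with boundary divisors $D_1,\dots,D_r$. The inclusion of $T$ extends to $e:\A^r\to\Gb$. The map $(u,s,u^-)\mapsto u\,e(s)\,u^-$ is an open immersion of $U\times\A^r\times U^-$, the translates of this big cell cover $\Gb$, and $D_i$ is given in it by $s_i=0$. Let $e_J=e(s)$, where $s_i=1$ for $i\in J$ and $s_i=0$ otherwise. The stabilizer of $e_J$ is generated by $P_J^-\times_{L_J}P_J$ and $Z(L_J)\times 1$.

Let $\cV\to\Gb$ be the $\bG$-equivariant $T$-torsor defined by the line bundles $\cO(D_i)$; it is the non-degenerate part of the Vinberg semigroup. The canonical sections give a $\bG$-invariant morphism $\cV\to\A^r$, and the part of $\cV$ over $T\subset\A^r$ is $G\times T$. Trivializing the $\cO(D_i)$ on the big cell by its coordinates, we lift $e$ to a section $\tilde e:\A^r\to\cV$. The map $(u,b,s,u^-)\mapsto ub\,\tilde e(s)\,u^-$ then identifies $U\times T\times\A^r\times U^-$ with the inverse image of the big cell. It follows that the orbit map $\bG\times\A^r\to\cV$ is smooth and surjective. Consequently
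\begin{equation}\label{smooth}
\bG\times\cV\to\cV\times_{\A^r}\cV,\quad(\gamma,v)\mapsto(\gamma v,v),\qquad\text{is smooth.}
\end{equation}

Let $\cV_\lambda\to\A^1$ be the pull-back of $\cV$ by $\lambda$, with its section $\varepsilon(t)=\tilde e(\lambda(t))$. For $t\neq0$ the fibre is $G$ and $\varepsilon(t)=\lambda(t)$. The fibre at $0$ is $\bG/\bH$, where
$$
\bH=P_I^-\times_{L_I}P_I .
$$
Indeed, the unipotent radicals fix $\varepsilon(0)$, the diagonal $L_I$ fixes every $\varepsilon(t)$, and $T\times1$ acts freely on the inverse image of the big cell. The subgroup $P_I\times N_I^-$ has dimension $\dim G$ and meets the stabilizer of each $\varepsilon(t)$ trivially. So we have an open immersion
\begin{equation}\label{chart}
N_I\times L_I\times N_I^-\times\A^1\to\cV_\lambda,\qquad(n,l,n^-,t)\mapsto nl\,\varepsilon(t)\,n^-.
\end{equation}

We compactify $\cV_\lambda$ as follows. Let $\cG$ be the blow-up of $\Gb\times\A^1$ along $\bigcap_{i\notin I}D_i\times\{0\}$. It is proper over $\A^1$. Let $\widetilde{\A}$ be the blow-up of $\A^r\times\A^1$ along the subspace defined by $t=0$ and $s_i=0$ for $i\notin I$. Blowing up commutes with flat base change, so $\cV\times_{\A^r}\widetilde{\A}$ is a $T$-torsor over $\cG$. The map $(a,t)\mapsto(a\lambda(t),t)$ lifts to an open immersion $T\times\A^1\to\widetilde\A$. The part of the torsor above this open set is $T\times\cV_\lambda$. Thus $\cV_\lambda$ is an open subset of $\cG$, over which the torsor is trivial.

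\subsection{Limits of a double coset}\label{limits}

Let $\phi^-:U^-\to\Ga$ be generic. Put
$$
\bU=U\times U^-,\qquad\Phi(u,u^-)=\phi(u)-\phi^-(u^-).
$$
In the $\bG$-varieties above, null points are taken with respect to $(\bU,\Phi)$.

Fix $g\in N_G(T)$ with image $w_I$. Then $g\in L_I$ and $gU_I^-g^{-1}=U_I$. The orbit $\Omega=UgU^-$ is closed in $G$, being the orbit of a unipotent group in an affine variety. The map $(u,n^-)\mapsto ugn^-$ is an isomorphism $U\times N_I^-\to\Omega$.

Let $\cO=k[[z]]$ and $E=k((z))$.

\begin{lemma}\label{arc}
Let $t\in\cO$ be non-zero, and let $x=u\,g\lambda(t)\,n^-$ with $u\in U(E)$ and $n^-\in N_I^-(E)$. If the limit $x_0\in\Gb(k)$ of $x$ is not null, then $u\in U(\cO)$ and $n^-\in N_I^-(\cO)$.
\end{lemma}

\begin{proof}
Let $m$ be the valuation of $t$. Write $x=k_1\mu(z)k_2$ with $k_1,k_2\in G(\cO)$ and $\mu$ dominant, and let $J=\{i\,|\,\langle\alpha_i,\mu\rangle=0\}$. Then $x_0=k_1(0)e_Jk_2(0)$. This point is fixed by $k_1(0)N_J^-k_1(0)^{-1}\times1$ and by $1\times k_2(0)^{-1}N_Jk_2(0)$. Apply Lemma \ref{simple}, and its analogue for $U^-$. Since $x_0$ is not null, $k_1(0)$ and $k_2(0)$ lie in the open set $N_JL_JN_J^-$. Hence $k_1$ and $k_2$ lie in $N_J(\cO)L_J(\cO)N_J^-(\cO)$.

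Conjugation by $\mu(z)^{-1}$ sends $N_J^-(\cO)$ to elements congruent to $1$ modulo $z$, and conjugation by $\mu(z)$ preserves $N_J(\cO)$. We may therefore move the $N_J^-$-component of $k_1$ across $\mu(z)$, decompose its product with $k_2$, and move the new $N_J$-component back. We obtain
\begin{equation}\label{xform}
x\in N_J(\cO)\;\mu(z)L_J(\cO)\;N_J^-(\cO).
\end{equation}
In particular $w_I\in W_J$, so $I\subset J$.

We claim that $\xi=\mu-m\lambda$ is zero. Let $i\notin I$, and let $\omega$ be a positive multiple of the fundamental weight $\omega_i$ which is a character of $T$. Consider the simple module of lowest weight $-\omega$, and let $\Delta$ be the diagonal matrix coefficient of its lowest weight vector. The function $\Delta$ is invariant under $U$ on the left and under $U^-$ on the right, and its restriction to $L_I$ is a character. So $\Delta(x)$ has valuation $-m\langle\omega,\lambda\rangle$. On the other hand, the Cartan decomposition of $x$ shows that this valuation is at least $-\langle\omega,\mu\rangle$. If $i\notin J$, there is equality by (\ref{xform}). Thus
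$$
\langle\omega_i,\xi\rangle\geq0\quad(i\notin I),\qquad\langle\omega_i,\xi\rangle=0\quad(i\notin J).
$$
Moreover $\langle\alpha_i,\xi\rangle$ is $0$ for $i\in I$ and is $-m\leq0$ for $i\in J\smallsetminus I$. For an invariant inner product, $(\xi,\xi)$ is a sum of positive multiples of the products $\langle\omega_i,\xi\rangle\langle\alpha_i,\xi\rangle$. All these are $\leq0$, so $\xi=0$.

If $m=0$, then $x\lambda(t)^{-1}$ lies in $G(\cO)\cap\Omega(E)=\Omega(\cO)$, and we are done. If $m>0$, then $J=I$. The lemma now follows from (\ref{xform}) and the uniqueness of the decomposition in $N_IL_IN_I^-$.
\end{proof}

\subsection{Whittaker sheaves on the flag variety}

Let $y\in Y$, let $V$ be the unipotent radical of a Borel subgroup opposite to $y$, and let $\eta:V\to\Ga$ be generic. The \emph{Whittaker sheaf} $A$ is the sheaf $\cL_\psi(\eta)$ on $Vy\simeq V$, extended by zero to $Y$. By (\ref{null}), every $\eta$-equivariant complex $\cE$ on $Y$ is isomorphic to $A\otimes\cE_y$.

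\begin{lemma}\label{gauss}
If $C\subset Y$ is an orbit of the Borel subgroup $y$, then $\chi_c(C,A)=(-1)^{\dim C}$.
\end{lemma}

\begin{proof}
For $w\in W$, let $T_w$ be the functor of pull-back followed by direct image with proper support along the variety of pairs in relative position $w$. It preserves $\eta$-equivariance. For a simple reflection $s$, the stalk of $T_sA$ at $y$ is $R\Gamma_c(\Gm,\cL_\psi)=\Q[-1]$. So $T_sA\simeq A[-1]$. Using a reduced expression we get $T_wA\simeq A[-l(w)]$. Finally, $R\Gamma_c(C,A)$ is the stalk at $y$ of $T_wA$ for some $w$ of length $\dim C$.
\end{proof}

\section{Bessel functions and gamma functions}

In this section $G$ is arbitrary. We deduce Theorem \ref{main} from Theorem \ref{geom}.

\subsection{Spectral description}

\begin{proposition}[Curtis]\label{curtis}
If $\pi=\pi(S,\theta)$, then for all $g\in G^F$
$$
J_\pi(g)=\epsilon_G\epsilon_S\,q^{-\nu}\sum_{u\in U^F}\psi(-\phi(u))\,R_S^G(\theta)(ug).
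$$
\end{proposition}

\begin{proof}
The right hand side of (\ref{defJ}) makes sense for any irreducible character. It is the trace of $e_\psi g$, where $e_\psi$ is the idempotent of $\psi\circ\phi$, so it vanishes on non-generic characters. Now use Theorem \ref{GGthm}.
\end{proof}

\begin{remark}
Suppose the center of $G$ is connected. Each Lusztig series then contains one generic character, so $\pi\mapsto J_\pi(g)$ extends uniquely to a gamma function which is admissible in the sense of \cite{LL}. The proposition computes its transfer to $S$. As in \cite{LL}, we next realize all these transfers by one complex, with a Weil structure depending on $S$.
\end{remark}

\subsection{Geometric realization}

For $g\in G^F$ put
$$
\cC=R\Gamma_c\big(U,\,\cL_\psi(-\phi)\otimes i_g^*K_{S,\theta}\big),\qquad i_g(u)=ug.
$$
Apply Proposition \ref{curtis} and Theorem \ref{LS} over $\F_{q^n}$. The trace formula gives
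\begin{equation}\label{trace}
J_{\pi_n}(g)=(\epsilon_G\epsilon_S)^n\,q^{-n\nu}\sum_i(-1)^i\,{\rm Tr}\big(F^n,H^i(\cC)\big).
\end{equation}

\begin{proposition}\label{real}
If $g$ is not relevant, then $\cC=0$. If $g\in Bw_Iw_0B$ is relevant, then over a finite extension of $\F_q$
$$
\cC\simeq R\Gamma_c\big(X_g,\cL_\psi(-f)\otimes\tau^*\cL\big)[-2(\nu-d_I)](d_I-\nu),
$$
with $\cL$ as in (\ref{springer}).
\end{proposition}

\begin{proof}
By (\ref{springer}), $\cC$ is the cohomology with compact support of
$$
Z=\{(u,y)\in U\times Y\,|\,ugy=y\}
$$
with coefficients in $\cL_\psi(-\phi(u))\otimes\tilde\tau(ug,y)^*\cL$.

Suppose $y\notin Uy_-$. By Lemma \ref{simple}, $y$ is fixed by a subgroup $\Ga\subset U$ on which $\phi$ is linear and non-zero. This subgroup acts freely by left multiplication on the fibre of $Z$ over $y$, and it preserves $\tilde\tau$. So this fibre has no cohomology.

Over the open orbit, write $y=u_1y_-$ and $u=u_1u_2$. This part of $Z$ becomes
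$$
\{(u_1,u_2)\in U\times U\,|\,u_2gu_1\in B^-\},
$$
with coefficients in $\cL_\psi(-\phi(u_1)-\phi(u_2))\otimes\tau(u_2gu_1)^*\cL$. It is a torsor over $UgU\cap B^-$ under the connected unipotent group $U\cap gUg^{-1}$. If $g$ is not relevant, the fibres have no cohomology by Lemma \ref{rel}. If $g$ is relevant, the fibres are affine spaces of dimension $\nu-d_I$ and the sheaf is a pull-back from $X_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{geom} with $\psi^{-1}$ in place of $\psi$. By Proposition \ref{real}, $\cC$ has one non-zero cohomology group, in degree $2\nu-d_I$ and of dimension $h_I$. The variety $X_g$ is smooth, its coefficient sheaf is pure of weight $0$, and $H_c^*=H^*$. By Deligne's theorem \cite{De2}, $H^{2\nu-d_I}(\cC)$ is pure of weight $2\nu-d_I$ for some power of $F$, and hence for $F$. Let $b_1,\dots,b_{h_I}$ be the eigenvalues of $F$ on it. By (\ref{trace}), the numbers $a_j=\epsilon_G\epsilon_S\,q^{d_I-\nu}b_j$ have the required properties.
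\end{proof}

\section{The cohomology of $X_g$}

We now prove Theorem \ref{geom}.

\subsection{Reductions}

The quotient map $G\to G_{\rm ad}$ identifies $X_g$ with the corresponding variety for $G_{\rm ad}$. The map $\tau$ sends $X_g$ into one coset of the maximal torus $T_{\rm der}$ of the derived group. Every Kummer sheaf on $T_{\rm der}$ is the pull-back of one on $T_{\rm ad}$. Indeed, Kummer sheaves are classified by the tensor product of the character lattice with the divisible group $(\mathbb{Q}/\mathbb{Z})_{p'}$, and $T_{\rm der}\to T_{\rm ad}$ is an isogeny. So we may assume that $G$ is adjoint. We may also assume $g\in N_G(T)$, since this changes $f$ only by a constant.

Translate everything on the right by $\dot w_0$, and put $\phi^-(u^-)=\phi(\dot w_0u^-\dot w_0^{-1})$. We are then in the setting of \S\ref{limits}. The element $g$ now has image $w_I$, and relevance says that
\begin{equation}\label{relev}
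\phi(gu^-g^{-1})=\phi^-(u^-)\qquad(u^-\in U_I^-).
\end{equation}
The function $f$ on $\Omega=UgU^-$ is $f(ugu^-)=\phi(u)+\phi^-(u^-)$. The variety to be studied is
$$
X=\Omega\cap\Sigma,\qquad\Sigma=B^-\dot w_0=\{x\in G\,|\,xy_+=y_-\}.
$$
It is closed in $G$, hence affine. The open subset $\Omega\cap U\Sigma$ of $\Omega$ is isomorphic to $U\times X$, and $\dim\Omega=\nu+d_I$. So $X$ is smooth of pure dimension $d_I$.

The variety $\Sigma$ is an orbit of $\bB=B^-\times B$. Let $\cB$ be the pull-back of $\cL$ to $\Sigma$, extended by zero to $G$. Its pull-back under the action map is $\cL'\boxtimes\cB$, where $\cL'$ is a local system of rank one on $\bB$. Note that
\begin{equation}\label{open}
\bU\times\bB\to\bG,\quad(u,b)\mapsto ub^{-1},\qquad\text{is an open immersion.}
\end{equation}

\subsection{Transversality}

We treat two situations together. In each we have a variety $\cA$ over $\A^r$, an open subset $\cA^\circ$ and a closed subset $\cA_0$. For an $\cA$-scheme $Z$ we write $j:Z^\circ\to Z$ and $i:Z_0\to Z$ for their inverse images. We also have a functor $\Theta$ from complexes on $Z^\circ$ to complexes on $Z_0$. We put $\cY=\cV\times_{\A^r}\cA$, so that $\cY^\circ=G\times\cA^\circ$, and we specify a locally closed subvariety $O\subset\cY$.

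\medskip
(a) Here $\cA=\A^r$, $\cA^\circ=T$, $\cA_0=\A^r\smallsetminus T$ and $\Theta=i^*j_*$. We take $O=\Omega\times T$.

\medskip
(b) Here $\cA=\widetilde\A$, $\cA^\circ=T\times\Gm$, and $\cA_0$ is the fibre over a point $t_0\in\A^1$. We put $\Theta=\Psi_{t_0}j_!$, where $\Psi_{t_0}$ denotes nearby cycles at $t_0$. We take $O=T\times O'$, where
$$
O'=\{u\,g\,\varepsilon(t)\,n^-\,|\,u\in U,\ n^-\in N_I^-,\ t\in\A^1\}\subset\cV_\lambda.
$$
By (\ref{chart}), $O'$ is locally closed and isomorphic to $U\times N_I^-\times\A^1$. We define $f$ on it as $\phi(u)+\phi^-(n^-)$.

\medskip
In both cases $\Theta$ commutes with smooth pull-back, with direct image by closed immersions, and with tensor product by local systems on $Z$. The variety $O$ is $\bU$-stable and smooth over $\cA$, and $O^\circ$ is dense in $O$. Let $\cW$ be the sheaf $\cL_\psi(f)$ on $O$, extended by zero to $\cY$. It is $\Phi$-equivariant by (\ref{relev}). We write $\cB$ also for the pull-back of $\cB$ to $\cY^\circ$.

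\begin{lemma}\label{bdry}
Every point of $\overline O\smallsetminus O$ is null.
\end{lemma}

\begin{proof}
A point $v\in\overline O(k)$ is the center of an arc ${\rm Spec}\,\cO\to\cY$ whose generic point lies in $O^\circ$. The image of this generic point in $G$ has the form $x=ug\lambda(t)n^-$, with $t=1$ in case (a).

Suppose the image of $v$ in $\Gb$ is null. The corresponding subgroup $\Ga$ acts trivially on $\cA$. It acts on a fibre of $\cV\to\Gb$ through a homomorphism $\Ga\to T$, hence trivially. So $v$ is null.

Otherwise $u$ and $n^-$ are integral, by Lemma \ref{arc}. In case (a) the image of the arc in $\Gb$ then lies in $\Omega$. In case (b) its image in $\cG$ is the arc $ug\varepsilon(t)n^-$ of $O'$. In both cases $v\in O$.
\end{proof}

\begin{proposition}\label{trans}
On $\cY_0$ we have $\Theta(\cW\otimes\cB)\simeq\cW\otimes\Theta(\cB)$.
\end{proposition}

\begin{proof}
Put $Z=\cY\times_\cA\cY$. We first prove the external version
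\begin{equation}\label{ext}
\Theta(\cW\boxtimes\cB)\simeq\cW\boxtimes\Theta(\cB)\qquad\text{on }Z_0.
\end{equation}
Let $\bU$ act on the first factor only. This is an action over $\cA$, so the left hand side is $\Phi$-equivariant. By Lemma \ref{bdry} and (\ref{null}), it vanishes at the points whose first coordinate is in $\overline O\smallsetminus O$. In the complement of these points, $O\times_\cA\cY$ is closed. It is smooth over the second factor, and $\cW$ is a local system on it. So both sides of (\ref{ext}) are the extension by zero of the same complex on $(O\times_\cA\cY)_0$.

Now consider
$$
\rho:\bU\times\bB\times\cY\to Z,\qquad(u,b,v)\mapsto(uv,bv).
$$
In terms of $v'=bv$, this map is $(ub^{-1}v',v')$. It is therefore smooth, by (\ref{smooth}) and (\ref{open}). By equivariance,
$$
\rho^*(\cW\boxtimes\cB)\simeq\cL_\psi(\Phi)\boxtimes\cL'\boxtimes(\cW\otimes\cB).
$$
Hence $\rho^*\Theta(\cW\boxtimes\cB)\simeq\cL_\psi(\Phi)\boxtimes\cL'\boxtimes\Theta(\cW\otimes\cB)$. Restrict to $u=b=1$, where $\rho$ is the diagonal, and compare with (\ref{ext}).
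\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}(1)]
In case (a), $\cW$ is zero on $\cY_0$. So $j_*(\cW\otimes\cB)$ vanishes on $\cY_0$. The map $\cV\to\Gb$ is smooth and surjective, and $\cW\otimes\cB$ is the pull-back of $\cF$, regarded as a sheaf on $G$. It follows that the two direct images of $\cF$ from $X$ to $\Gb$ coincide. As $\Gb$ is proper, $H_c^i(X,\cF)\simeq H^i(X,\cF)$. Since $X$ is smooth and affine, Artin's theorem shows that the first group vanishes for $i<d_I$ and the second for $i>d_I$.
\end{proof}

\subsection{The Euler characteristic}\label{euler}

It remains to prove that $\chi_c(X,\cF)=(-1)^{d_I}h_I$. By Lemma \ref{tame} we may assume $\cL$ trivial.

For $t\neq0$ put $X_t=O'_t\cap\Sigma$, so that $X_1=X$. Extend the sheaf $\cL_\psi(f)$ by zero from the total space of this family to $\Gb\times\Gm\subset\cG$. Since $\cG$ is proper over $\A^1$, the nearby cycles of this sheaf at $t_0$ compute the cohomology with compact support of the geometric generic fibre $X_{\rm gen}$.

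These nearby cycles are given by Proposition \ref{trans}, case (b). They are supported on $O'_{t_0}$. Restricting to a section of the torsor over $\cV_\lambda$, we get
\begin{equation}\label{special}
\chi_c(X_{\rm gen},\cL_\psi(f))=\chi_c\big(O'_{t_0},\cL_\psi(f)\otimes\Psi_{t_0}\cB'\big),
\end{equation}
where $\cB'$ is the constant sheaf on $\Sigma\times\Gm\subset\cV_\lambda$. For $t_0=1$ the right hand side is $\chi_c(X,\cF)$, because $\cB'$ is a constant family near $t=1$. We shall compute it for $t_0=0$.

\bigskip
{\bf The nearby cycles at $0$}
\bigskip

\noindent Let $\cK$ be the nearby cycles at $0$ of the constant sheaf on the graph
$$
\{(y,y',t)\in Y\times Y\times\Gm\,|\,y=\lambda(t)y'\}.
$$
Consider the smooth maps
$$
o:\bG\times\A^1\to\cV_\lambda,\quad(\gamma,t)\mapsto\gamma\varepsilon(t),\qquad\quad
\sigma:\bG\to Y\times Y,\quad(g_1,g_2)\mapsto(g_1^{-1}y_-,\,g_2^{-1}y_+).
$$
The inverse image of $\Sigma\times\Gm$ under $o$ equals the inverse image of the graph under $\sigma\times{\rm id}$. Therefore
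\begin{equation}\label{compare}
o_0^*\,\Psi_0\cB'\simeq\sigma^*\cK .
\end{equation}

The fixed locus of $\lambda$ in $Y$ has $h_I$ connected components $Y_c$, each isomorphic to the flag variety of $L_I$. Put $Y_c^+=N_IY_c$ and $Y_c^-=N_I^-Y_c$. Let $\kappa^\pm:Y_c^\pm\to Y_c$ be the retractions, which are $L_I$-equivariant. The variety
$$
Z_c=Y_c^-\times_{Y_c}Y_c^+\subset Y\times Y
$$
is the $\bH$-orbit of $(y,y)$, for any $y\in Y_c$.

\begin{lemma}\label{K}
The group $\bH$ has finitely many orbits on $Y\times Y$, and the cohomology sheaves of $\cK$ are constant on each of them. The stalks of $\cK$ have Euler characteristic $1$ on the orbits $Z_c$, and $0$ on the other orbits.
\end{lemma}

\begin{proof}
Using $N_I^-\times N_I$ and then the Bruhat decomposition of $L_I$, we see that every orbit contains a pair $(y,y')$ of $T$-fixed points. Let $B_y$ and $B_{y'}$ be the corresponding Borel subgroups. The stabilizer of $(y,y')$ is the semidirect product of $(B_y\cap N_I^-)\times(B_{y'}\cap N_I)$ by $B_y\cap B_{y'}\cap L_I$, so it is connected. The $\bH$-orbits on $Y\times Y$ correspond to the $\bB$-orbits on $\bG/\bH$, with isomorphic stabilizers. The complex $\Psi_0\cB'$ is $\bB$-equivariant, so its cohomology sheaves are constant on $\bB$-orbits. The first assertion now follows from (\ref{compare}), since $\sigma$ has connected fibres.

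Let $\Gm$ act diagonally on $Y\times Y$ through a regular cocharacter of $T$. This action preserves the graph. Let $C_y$ be the attracting cell of $y\in Y^T$. At $(y,y')$, the hyperbolic localization of the constant sheaf on the graph is the constant family $R\Gamma_c(C_y\cap C_{y'})$. By Richarz's theorem,
$$
\chi_c(C_y\times C_{y'},\cK)=\chi_c(C_y\cap C_{y'}),
$$
which is $1$ if $y=y'$ and $0$ otherwise. The intersections of $C_y\times C_{y'}$ with the $\bH$-orbits are stable under the diagonal $T$, and the only fixed point is $(y,y')$. So the left hand side is the Euler characteristic of the stalk $\cK_{(y,y')}$.
\end{proof}

\bigskip
{\bf End of the proof}
\bigskip

\noindent The map $(u,u^-)\mapsto ug\,\varepsilon(0)\,u^-$ is a torsor $U\times U^-\to O'_0$ under a group isomorphic to $U_I$. Its fibres are affine spaces, so we may compute (\ref{special}) on $U\times U^-$. By (\ref{compare}), the pull-back of $\Psi_0\cB'$ is the restriction of $\cK$ along the open immersion
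$$
U\times U^-\to Y\times Y,\qquad(u,u^-)\mapsto(g^{-1}u^{-1}y_-,\,u^-y_+).
$$
Under this immersion, $\cL_\psi(f)$ extended by zero becomes $A_1\boxtimes A_2$, where $A_1$ and $A_2$ are the following Whittaker sheaves:
\begin{itemize}
\item $A_1$ is attached to the point $g^{-1}y_-$, the group $g^{-1}Ug=U_I^-N_I$ and the homomorphism $u\mapsto-\phi(gug^{-1})$;
\item $A_2$ is attached to the point $y_+$, the group $U^-$ and the homomorphism $\phi^-$.
\end{itemize}
By Lemma \ref{K},
\begin{equation}\label{sum}
\chi_c(X,\cF)=\sum_c\chi_c(Z_c,A_1\boxtimes A_2)=\sum_c\chi_c\big(Y_c,\ \kappa^-_!(A_1|_{Y_c^-})\otimes\kappa^+_!(A_2|_{Y_c^+})\big).
\end{equation}

By (\ref{relev}), the two direct images in (\ref{sum}) are equivariant under $U_I^-$ for opposite generic homomorphisms. So they vanish outside the open $U_I^-$-orbit of $Y_c$. This orbit is an affine space, and their tensor product is constant on it. It contains the point $y_c$ fixed by $B\cap L_I$. The term of index $c$ is therefore
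$$
\chi_c(N_I^-y_c,A_1)\cdot\chi_c(N_Iy_c,A_2).
$$

Since $TU_I$ fixes $y_c$, the cell $N_Iy_c$ is an orbit of $B$, which is the Borel subgroup $y_+$. Likewise $N_I^-y_c$ is an orbit of $TU_IN_I^-$, which is the Borel subgroup $g^{-1}y_-$. Lemma \ref{gauss} thus applies to both factors. For each root $\beta$ of $N_I$, exactly one of $\pm\beta$ is a root of the Borel subgroup $y_c$. Hence the dimensions of the two cells add up to $d_I$, and each term of (\ref{sum}) equals $(-1)^{d_I}$.

There are $h_I$ terms, so $\chi_c(X,\cF)=(-1)^{d_I}h_I$. Together with (1), this proves Theorem \ref{geom}(2).\qed

\end{document}
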